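\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}

\title{Partial Regularity of Global Weak Solutions to the Two-Dimensional Compressible Navier--Stokes Flows with Degenerate Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional barotropic Navier--Stokes equations with the degenerate viscous force $\div(\rho\na u)$. They contain the shallow water model of Lions (1998), for which Li--Xin (2015) constructed global weak solutions. For every $\ga>1$ and all smooth periodic data, of any size, without symmetry and with vacuum allowed, we construct a global weak solution which is $C^\infty$, with positive density, on an open set carrying the whole mass at every time. Almost every fluid particle follows a smooth path and never meets a vacuum or a singularity. The proof combines a decay estimate for the local dissipation, valid next to vacuum, with a maximum principle for the density in a shrinking domain that travels with the particle.
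\end{abstract}

\section{Introduction and main results}

A viscous barotropic fluid with density $\rho\ge0$ and velocity $u$ obeys
\[
\rho_t+\div(\rho u)=0,\qquad (\rho u)_t+\div(\rho u\otimes u)-\div\mathbb S+\na\rho^\ga=0,
\]
where $\ga>1$ and $\mathbb S$ is the viscous stress. We consider $\mathbb S=\rho\na u$ on the torus $\T=\R^2/\mathbb Z^2$, that is,
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)-\div(\rho\na u)+\na\rho^\ga=0,\\
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{cases}
\end{equation}
For $\ga=2$ this is the viscous shallow water model whose Cauchy problem was posed by Lions \cite[Section 8.4]{Lions}.

When the viscosities are constant, global weak solutions with large data were obtained by Lions \cite{Lions} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP}; see Liu--Zhang \cite{LZ} for the range $\ga>9/8$ in three dimensions. For small energy, Hoff--Santos \cite{HS} described the particle paths and the propagation of singularities. With constant shear viscosity and bulk viscosity $\rho^\beta$, large planar flows are globally regular. This was proved by Vaigant--Kazhikhov \cite{VK} for $\beta>3$ and recently by Fan--Huang--Lei \cite{FHL} for $\beta=1$. All these works use the effective viscous flux, whose regularity depends on the shear viscosity being constant.

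For viscosities that vanish at vacuum, Bresch--Desjardins \cite{BD} discovered an entropy (the BD entropy) which bounds $\na\sqrt\rho$ in $L^2$, and Mellet--Vasseur \cite{MV} proved the stability of weak solutions. Li--Xin \cite{LX} and Vasseur--Yu \cite{VY} then constructed global weak solutions, and \cite{LX} settled the problem of Lions for \eqref{ns}. More general viscosities were treated by Bresch--Vasseur--Yu \cite{BVY}.

What these weak solutions look like is understood only in special cases. Li--Li--Xin \cite{LLX} analysed their regularity and vacuum states in one dimension, and Guo--Li--Xin \cite{GLX} their Lagrangian structure under spherical symmetry. Global smooth solutions are known for small data \cite{Sund}, for large radial data (Chen--Zhang--Zhu \cite{CZZ}, Huang--Meng--Zhang \cite{HMZ}), and for large axisymmetric data with swirl (Huang--Lei--Meng \cite{HLM}). Without symmetry they are also known when a suitable capillarity is added \cite{HMZ2}. For general large data, to our knowledge, no global weak solution of \eqref{ns} was known to be smooth near even one point once the local classical solution has ended. For incompressible flows the corresponding question is answered by the theorem of Caffarelli--Kohn--Nirenberg \cite{CKN}. The aim of this paper is to prove a partial regularity theorem for \eqref{ns}.

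We assume that, for some nonempty open set $O\subset\T$,
\begin{equation}\label{data}
\begin{cases}
u_0\in C^\infty(\T),\qquad \sqrt{\rho_0}\in H^1(\T),\\
\rho_0\text{ is smooth and positive in }O,\qquad \rho_0=0\text{ a.e. outside }O.
\end{cases}
\end{equation}
Every smooth $\rho_0\ge0$ with $\rho_0\not\equiv0$ is admissible, because $\sqrt{\rho_0}$ is then Lipschitz. Weak solutions are understood as in \cite{LX}.

\begin{definition}\label{def}
A pair $(\rho,u)$ with $\rho\ge0$ is a global weak solution of \eqref{ns} if, for every $T>0$,
\[
\rho\in C([0,T];L^\ga),\quad \na\sqrt\rho,\ \sqrt\rho u\in L^\infty(0,T;L^2),\quad \na\rho^{\ga/2}\in L^2(0,T;L^2),
\]
if the continuity equation holds in distributions with $\rho(0)=\rho_0$, and if
\begin{multline*}
\int\rho_0u_0\cdot\phi(0)\,dx+\iint\Big(\rho u\cdot(\phi_t+\Delta\phi)+\rho u\otimes u:\na\phi+\rho^\ga\div\phi\\
+2\sqrt\rho u_k\,\pa_i\sqrt\rho\,\pa_i\phi_k\Big)dxdt=0
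\end{multline*}
for all $\phi\in C_c^\infty([0,\infty)\times\T;\R^2)$. Its regular set $\cR$ is the largest relatively open subset of $[0,\infty)\times\T$ on which $(\rho,u)$ agrees a.e. with a $C^\infty$ pair having positive density. We write $\cR_t=\{x:(t,x)\in\cR\}$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $\ga>1$ and assume \eqref{data}. Then \eqref{ns} has a global weak solution with the following properties.
\begin{enumerate}
\item[(i)] For every $t\ge0$, $\rho(t)=0$ a.e. outside the open set $\cR_t$.
\item[(ii)] For every $T>0$ there are an open set $O_T\subset O$ with $|O\setminus O_T|=0$ and a smooth map $X:[0,T]\times O_T\to\T$ such that $X(0,a)=a$, $X(t,a)\in\cR_t$, and
\[
\pa_tX=u(t,X),\qquad \rho(t,X)\det\na_aX=\rho_0 .
\]
Each $X(t,\cdot)$ is a diffeomorphism onto an open set of full mass.
\item[(iii)] With the convention that the integrand is zero when $|\T\setminus\cR_t|=0$,
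\[
\int_0^\infty\frac{dt}{\log(e/|\T\setminus\cR_t|)}<\infty .
\]
\item[(iv)] The energy $E=\int(\frac12\rho|u|^2+\frac{\rho^\ga}{\ga-1})dx$ satisfies, for a.e. $t$,
\[
E(t)+\int_0^t\int_{\cR_{t'}}\rho|\na u|^2dxdt'\le E(0).
\]
\end{enumerate}
\end{theorem}

Some remarks follow.

\begin{remark}
For $\ga=2$, the problem of Lions thus has a global solution that is classical on an open set containing almost every fluid particle. Neither the singularities of $\rho_0$ nor those which may form later can spread to a positive amount of mass. By (iii), the vacuum and the singular set together have very small area at most large times.
\end{remark}

\begin{remark}
Robinson--Sadowski \cite{RS} deduced from \cite{CKN} that almost every particle of an incompressible flow avoids the singular set. Here the order is reversed. The density is not smoothed by the equations, so regularity has to be carried from $t=0$ along the particle paths.
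\end{remark}

\begin{remark}
The theorem concerns the solution constructed below. It does not assert uniqueness or the absence of singularities. The proof uses all the moments $\int\rho|u|^pdx$, and it uses that the BD entropy is scale invariant in the plane. It therefore does not cover the symmetric stress $\rho(\na u+\na u^{\rm tr})$ or three dimensions.
\end{remark}

Let us describe the proof. We follow a particle $X(t)$ and keep the density H\"older continuous in a neighbourhood of radius $R(t)$. The radius shrinks at a rate given by a maximal function of the dissipation, which is integrable along most paths. Maximal functions are used along paths in \cite{CD,BJ}, and shrinking domains go back to the abstract Cauchy--Kovalevskaya theorem \cite{Nir}. There are three difficulties.

First, nothing is known about the flow just outside the neighbourhood, and the energy bound does not prevent a singularity from entering it at infinite speed. The key point is Lemma \ref{decay}. Near a boundary point, the BD entropy provides a scale at which the density is almost constant outside a very small set. At that scale the momentum equation is a perturbation of the heat equation, even if vacuum is present, and the local dissipation decays.

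Second, this decay holds only after averaging in time. We absorb short bursts of dissipation into the shape of the domain, through the corrector $\Gamma$ in \eqref{Gamma}. A maximum principle with doubled variables, in the spirit of \cite{IL}, then propagates the modulus of continuity.

Third, the argument must be run on smooth approximations. As in \cite{LX,FV}, we add a diffusion to the continuity equation. A constant diffusion coefficient is too large for our argument at the boundary of the domain. We therefore use a very small coefficient and raise it only while the H\"older norm of $\rho$ is large. The BD dissipation shows that this happens rarely (Lemma \ref{switch}).

The approximate solutions are built in Section 2. Section 3 contains the local estimates on the velocity, and Section 4 the estimates along particle paths. Theorem \ref{main} is proved in Section 5.

\section{Approximate solutions}

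Functions on $\T$ are regarded as periodic functions on $\R^2$, and $\int f=\int_{\T}f\,dx$. We write $[f]_E$ for the H\"older seminorm of exponent $3/4$ on $E$, and $[f]=[f]_{\R^2}$. Fix $0\le\zeta\in C_c^\infty(B_1)$ with integral one and $\zeta>0$ on $\overline{B_{1/2}}$, and let $\zeta_s=s^{-2}\zeta(\cdot/s)$. The symbol $C_0$ denotes absolute constants. Constants $C,c>0$ may depend on $\ga$, the data and $T$, but not on the parameter $\de$ below unless this is stated.

We use Trudinger's inequality
\begin{equation}\label{tru}
\|f-\textstyle\int f\|_{L^q}\le C_0\sqrt q\,\|\na f\|_{L^2},\qquad q\ge2,
\end{equation}
and its version on an annulus. We also use the following facts on the spaces $\cC^\sigma=B^\sigma_{\infty,\infty}$ over $\R^2$ or $\T$ (see \cite{BCD}):
\begin{gather}
L^8\subset\cC^{-1/4},\qquad \|fg\|_{\cC^{-1/4}}\le C_0\|f\|_{\cC^{-1/4}}\|g\|_{\cC^{1/2}},\label{prod}\\
\|w\|_{L^\infty(0,T;\cC^{\sigma+2})}\le C_{\sigma,T}\big(\|w(0)\|_{\cC^{\sigma+2}}+\|w_t-\Delta w\|_{L^\infty(0,T;\cC^\sigma)}\big).\label{heat}
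\end{gather}

\subsection{A priori estimates}

For small $\de>0$ let $\rho_0^\de=(\sqrt{\rho_0}*\zeta_{\de^{1/4}})^2+\de$. Then $\sqrt{\rho_0^\de}$ is bounded in $H^1$, $[\rho_0^\de]\le\de^{-3/4}$, and $\rho_0^\de\to\rho_0$ in every $L^p$, $p<\infty$, and in $C^1_{\rm loc}(O)$. Given a left-continuous step function $\ve(t)\in[\de^2,1]$, consider
\begin{equation}\label{app}
\begin{cases}
\rho_t+\div j=0,\qquad j=\rho u-\ve(t)\na\rho,\\
\rho u_t+j\cdot\na u-\div(\rho\na u)+\na\rho^\ga=0,\\
(\rho,u)|_{t=0}=(\rho_0^\de,u_0).
\end{cases}
\end{equation}
A solution is called smooth if $\rho>0$ and $(\rho,u)$ is continuous in time and smooth on each closed interval between jumps of $\ve$. We put $\ell=\log\rho$.

\begin{lemma}\label{apriori}
Smooth solutions on $[0,T]$ satisfy, with $C$ independent of $T$,
\begin{multline}\label{bd}
\sup_t\int\big(\rho+\rho^\ga+\rho|u|^2+|\na\sqrt\rho|^2\big)\\
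+\int_0^T\!\!\int\big(\rho|\na u|^2+|\na\rho^{\ga/2}|^2+\ve\rho|\na^2\ell|^2+\ve|\na^2\sqrt\rho|^2\big)\le C .
\end{multline}
Moreover, with $C$ depending on $T$ but not on $p\ge2$,
\begin{equation}\label{mom}
\sup_t\|\rho\|_{L^p}\le Cp,\qquad \sup_t\Big(\int\rho|u|^p\Big)^{1/p}\le Cp^{\ga}.
\end{equation}
\end{lemma}

{\it Proof.} First, mass is conserved, and testing the momentum equation with $u$ gives
\begin{equation}\label{en}
\frac d{dt}\int\Big(\frac12\rho|u|^2+\frac{\rho^\ga}{\ga-1}\Big)+\int\rho|\na u|^2\le0 .
\end{equation}

Next, let $w=j/\rho=u-\ve\na\ell$ and $D=\pa_t+w\cdot\na$. Then $D\ell=-\div w$, so $\rho D\pa_i\ell=-\pa_k(\rho\pa_iw_k)$. Hence $v=u+\na\ell$ satisfies
\[
\rho Dv_i+\pa_i\rho^\ga=\pa_k\big(\rho(\pa_ku_i-\pa_iu_k+\ve\pa_{ik}\ell)\big).
\]
Testing with $v$ yields
\begin{multline*}
\frac d{dt}\int\Big(\frac12\rho|v|^2+\frac{\rho^\ga}{\ga-1}\Big)+\int\Big(\rho|{\rm curl}\,u|^2+\frac{4(1+\ve)}\ga|\na\rho^{\ga/2}|^2+\ve\rho|\na^2\ell|^2\Big)\\
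=-\ve\int\rho\na^2\ell:\na u .
\end{multline*}
The right-hand side is controlled by Young's inequality and \eqref{en}. Integration by parts in $\int\rho|\na\ell|^4=\int|\na\ell|^2\na\ell\cdot\na\rho$ bounds this integral by $C_0\int\rho|\na^2\ell|^2$. Thus $\int|\na^2\sqrt\rho|^2\le C_0\int\rho|\na^2\ell|^2$, as in \cite{Ju}. This proves \eqref{bd}, and \eqref{tru} gives the first bound in \eqref{mom}.

Finally, following \cite{MV,Has}, test the equation for $u_i$ with $|u_i|^{p-2}u_i$. For $Y=(\int\rho|u_i|^p)^{1/p}$, Young's inequality gives $Y^{p-1}Y'\le\frac p4\int\rho^{2\ga-1}|u_i|^{p-2}$. Therefore
\begin{equation}\label{Yp}
(Y^2)'\le\frac p2\Big(\int\rho^{1+p(\ga-1)}\Big)^{2/p}\le Cp^{2\ga-1},
\end{equation}
which completes the proof. \hfill$\square$

\begin{lemma}\label{glob}
Problem \eqref{app} has a unique global smooth solution. On $[0,T]$, $1/\rho$ and all spatial derivatives of $(\rho,u)$ are bounded by constants which depend on $\de$ but not on the step function $\ve$. If $\ve\ge\ve_0$ on $(t_0,t)\subset(0,T)$, then
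\begin{equation}\label{duh}
[\rho(t)]\le[\rho(t_0)]+C\ve_0^{-15/16},
\end{equation}
with $C$ independent of $\de$.
\end{lemma}

{\it Proof.} The system for $(\ell,u)$ is semilinear parabolic, so it suffices to prove the bounds. By \eqref{mom}, $\rho u$ is bounded in $L^\infty(0,T;L^{16})$. Duhamel's formula and the estimate $[\na e^{\sigma\Delta}f]\le C_0\sigma^{-15/16}\|f\|_{L^{16}}$ give \eqref{duh}. In the rest of the proof, constants may depend on $\de$.

By \eqref{duh}, $\rho\le C$. The first inequality in \eqref{Yp} then gives $Y\le C\sqrt p$, so $\int\rho e^{2c|u|^2}\le C$ for some $c>0$. For $q\ge1$ and $f=\rho^{-q/2}$, the continuity equation yields
\begin{equation}\label{neg}
\frac d{dt}\int f^2+2\ve\int|\na f|^2\le\frac{q^2}\ve\int f^2|u|^2 .
\end{equation}
Take $q=1$ and $y=\int f^2$. Comparing $e^{c|u|^2}$ with $\rho^{-2}$, we find
\[
f^2|u|^2\le Cf^2\log(e+f)+\rho|u|^2e^{c|u|^2}.
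\]
Jensen's inequality and $\int f^3\le C_0y\|f\|_{H^1}$ give $\int f^2\log(e+f)\le y\log(e+C_0\|f\|_{H^1})$. Hence $y'\le C(1+y)\log(e+y)$, and $1/\rho$ is bounded in $L^\infty(0,T;L^1)$. By \eqref{mom}, $u$ is then bounded in $L^\infty(0,T;L^8)$. Moser's iteration applied to \eqref{neg} now gives $1/\rho\le C$.

Finally, the momentum equation reads
\begin{equation}\label{ueq}
u_t-\Delta u=\big((1+\ve)\na\ell-u\big)\cdot\na u-\frac\ga{\ga-1}\na\rho^{\ga-1}.
\end{equation}
By \eqref{prod} and \eqref{heat}, $\|u\|_{L^\infty\cC^{7/4}}\le C+C\|u\|_{L^\infty\cC^{3/2}}$. Interpolation with $L^8$ bounds the left-hand side. Apply \eqref{heat} alternately to the continuity equation, in the time variable $\int_0^t\ve$, and to \eqref{ueq}. This bounds all higher norms. \hfill$\square$

\subsection{Choice of the diffusion coefficient}

We now fix $\ve$ by a feedback rule. Start with $\ve=\de^2$. When $[\rho(t)]$ reaches $2\de^{-3/4}$, switch to $\ve=\de^{3/4}$. When it falls back to $\de^{-3/4}$, return to $\ve=\de^2$, and so on. By Lemma \ref{glob}, $t\mapsto[\rho(t)]$ is Lipschitz on $[0,T]$ with a constant independent of the switching times. There are therefore finitely many switches in $[0,T]$. The resulting global solution is denoted by $(\rho^\de,u^\de)$, or by $(\rho,u)$ until Section 5.

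\begin{lemma}\label{switch}
If $\de$ is small in terms of $T$, then
\begin{equation}\label{sw}
\sup_{0\le t\le T}[\rho(t)]\le3\de^{-3/4},\qquad \int_0^T\ve\,dt\le C\de^{3/2}.
\end{equation}
\end{lemma}

{\it Proof.} While $\ve=\de^{3/4}$, \eqref{duh} gives $[\rho]\le2\de^{-3/4}+C\de^{-45/64}$. This proves the first bound. At such times we also have, by \eqref{bd}, \eqref{mom} and the Gagliardo--Nirenberg inequality,
\[
\de^{-3/4}\le[\rho]\le C\|\na\rho\|_{L^8}\le C\|\na\sqrt\rho\|_{L^9}\le C\|\na^2\sqrt\rho\|_{L^2}^{7/9}.
\]
Thus $\ve\le\de^2+C\de^{3/2}\ve\|\na^2\sqrt\rho\|_{L^2}^2$ at all times, and \eqref{bd} gives the second bound. \hfill$\square$

\medskip
For $t<0$ we set $(\rho,u)=(\rho_0^\de,u_0)$, $j=0$ and $\ve=0$. Then, for all $t\le T$,
\begin{equation}\label{ext}
\rho_t+\div j=0,\qquad \rho u_t+j\cdot\na u=\div(\rho\na u-F),\qquad |F|\le C(\rho+\rho^\ga),
\end{equation}
where $F=\rho^\ga\mathbb I$ for $t>0$ and $F=\rho_0^\de\na u_0$ for $t<0$. H\"older's inequality with exponent $2|\log r|$ and \eqref{mom} give, for every fixed $q\ge0$,
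\begin{equation}\label{loc}
\fint_{B_r(x)}\rho(1+\rho+|u|)^q\le C_q|\log r|^{C_q},\qquad r\le1/4,\quad t\le T .
\end{equation}

\section{Local estimates on the velocity}

Let $Q_r(t,x)=(t-r^2,t]\times B_r(x)$, always with $t\le T$. From now on $\Lambda\ge2$ is a parameter, on which $C$ and $c$ may also depend. Note that $\ve\le r^{1/2}$ whenever $r\ge\de^{3/2}$.

\begin{lemma}\label{cacc}
For $\de^{3/2}\le r\le1/4$ and $U\in\R^2$,
\[
r^2\fint_{Q_{r/2}}\rho|\na u|^2\le C_0\fint_{Q_r}\rho|u-U|^2+Cr^{1/3}(1+|U|^2).
\]
\end{lemma}

{\it Proof.} Test \eqref{ext} with $(u-U)\phi^2$, where $\phi$ is a standard cutoff for $Q_{r/2}\subset Q_r$. This gives the inequality with the last term replaced by
\[
C_0r\fint_{Q_r}|j||u-U|^2+C_0r^2\fint_{Q_r}|F|^2/\rho .
\]
We have $|j|\le\rho|u|+2\ve\sqrt\rho|\na\sqrt\rho|$ and $r^2\fint_{B_r}|\na\sqrt\rho|^2\le C$. By \eqref{loc}, these terms are at most $C(r+\ve)|\log r|^C(1+|U|^2)$. \hfill$\square$

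\medskip
The next lemma is the main estimate of the paper. It assumes nothing about $\rho$ near $x$ except on one small disc at each scale.

\begin{lemma}\label{decay}
There are absolute constants $\eta,\kappa\in(0,1/4)$, and $s_0>0$ independent of $\de$, with the following property. Let $\de^{3/2}\le s\le s_0$ and $\Lambda^{-1}\le\bar\rho\le\Lambda$. Suppose that for every $r\in[s,s^{9/10}]$ the annulus $B_r(x)\setminus B_{r/2}(x)$ contains a disc of radius $r/20$ on which $|\rho(t)-\bar\rho|\le\eta\bar\rho/4$. Put
\[
\tau=s^{7/4},\qquad b=\|\na\sqrt{\rho(t)}\|_{L^2(B_{s^{9/10}}(x))}.
\]
Then
\begin{equation}\label{dec}
\frac1\tau\int_{t-2\tau}^t\|\sqrt\rho\na u\|_{L^2(B_s(x))}dt'\le C\big(s^\kappa+b|\log s|^{-4}\big).
\end{equation}
\end{lemma}

{\it Proof.} All discs below are centred at $x$. We write $A\lesssim B$ for $A\le C|\log s|^CB$.

{\it Step 1. The density is almost frozen.} Let $\nu=s^{11/10}$ and $t-3\tau\le t'\le t$. The continuity equation and \eqref{loc} give
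\[
|\rho(t')*\zeta_\nu-\rho(t)*\zeta_\nu|\lesssim\tau(\nu^{-1}+s^{1/2}\nu^{-2})\le2s^{1/20}.
\]
For $q=20/11<2$, $\na\rho$ is bounded in $L^q$ at each time. Hence $\int|\rho-\rho*\zeta_\nu|^q\le C\nu^q=Cs^2$. For small $s_0$ it follows that
\begin{equation}\label{frozen}
\big|\{|\rho(t')-\rho(t)|>\eta\bar\rho/2\}\cap B_{s^{9/10}}\big|\le Cs^2 .
\end{equation}

{\it Step 2. Choice of a scale.} Let $n=\lfloor\frac1{10}\log_2(1/s)\rfloor$ and $r_i=2^{-i}s^{9/10}$. For $0\le i<n$ put $A_i=B_{r_i}\setminus B_{r_{i+1}}$ and $b_i=\|\na\sqrt{\rho(t)}\|_{L^2(A_i)}$, so that $\sum b_i^2\le b^2\le C$.

Take a Lipschitz function of $\sqrt{\rho(t)}$ which vanishes where $|\rho(t)-\bar\rho|\le\eta\bar\rho/4$ and equals one on $Z_0=\{|\rho(t)-\bar\rho|>\eta\bar\rho/2\}$. It vanishes on a fixed fraction of $A_i$. Trudinger's inequality with exponent $2m$ therefore gives
\[
|Z_0\cap A_i|\le(C_1mb_i^2)^m|A_i|,\qquad m\ge1,
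\]
where $C_1$ depends only on $\eta$ and $\Lambda$. Call $A_i$ bad if $4C_1mb_i^2>1$. If there are bad annuli, their number is less than $4C_1mb^2$.

Let $m$ be the largest integer with $m\le n$ and $8C_1m^2b^2\le n$. Then
\begin{equation}\label{m}
m\ge c\sqrt n,\qquad\text{and either } m=n\ \text{ or }\ m\ge c\sqrt n/b .
\end{equation}
Since $\lfloor n/m\rfloor\ge4C_1mb^2$, there are $m$ consecutive annuli none of which is bad. Let $r$ be their outer radius. Then $2^{-m}r\ge s$ and $|Z_0\cap B_r|\le C_04^{-m}r^2$. By \eqref{frozen}, the space-time set $Z=\{|\rho-\bar\rho|>\eta\bar\rho\}$ satisfies
\begin{equation}\label{dry}
|Z(t')\cap B_r|\le C4^{-m}r^2,\qquad t-3\tau\le t'\le t .
\end{equation}

{\it Step 3. Comparison with the heat equation.} Dividing $\rho,j,F$ in \eqref{ext} by $\bar\rho$, we may assume $\bar\rho=1$. Fix $t'\in[t-2\tau,t]$. For $2^{-m/2}r\le\varrho\le r$ let $Q_\varrho=Q_\varrho(t',x)$ and
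\[
I(\varrho)=\min_{U\in\R^2}\Big(\fint_{Q_\varrho}\rho|u-U|^2\Big)^{1/2}.
\]
Since $\varrho^2\le\tau$, \eqref{dry} shows that $Z$ fills at most a fraction $C2^{-m}$ of $Q_\varrho$. By \eqref{loc}, $I(\varrho)\lesssim1$, and the minimizer satisfies $|U|\lesssim1$.

Put $\varsigma=2^{-m/20}$, and let $\|\cdot\|_p$ be the $L^p$ norm for the normalized measure on $Q_{\varrho/2}$. For fixed $q$, \eqref{loc} and the Cauchy--Schwarz inequality give
\begin{equation}\label{small}
\|1_Z\sqrt\rho(1+\rho+|u|)^q\|_6\lesssim2^{-m/12}.
\end{equation}
Also $\varrho^{1/6}+\ve\le2\cdot2^{-m}$, because $2^{-m}\ge s^{1/10}$. By \eqref{m}, any quantity which is $\lesssim2^{-m/12}$ is at most $C\varsigma$. In particular, Lemma \ref{cacc} gives
\begin{equation}\label{cac2}
\varrho\|\sqrt\rho\na u\|_2\le C_0I(\varrho)+C\varsigma .
\end{equation}

Let $\chi=\chi(\rho)\in[0,1]$ be a smooth function which equals one on $[3/4,5/4]$ and vanishes outside $[1/2,3/2]$. By \eqref{ext}, $W=\rho(u-U)$ solves
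\[
W_t-\Delta W=\Delta g+\div f,
\]
where
\[
g=(\chi-\rho)(u-U),\qquad f=(\rho-\chi)\na u-(\na\chi+j)\otimes(u-U)-F .
\]
Outside $Z$ we have $|\rho-\chi|\le\eta$ and $\na\chi=0$. On $Z$ we have $|\rho-\chi|\le\rho$ and $|\na\chi|\le C_0\sqrt\rho|\na\sqrt\rho|$. Recall also that $\varrho\|\na\sqrt\rho\|_2\le C$. H\"older's inequality with $\frac23=\frac12+\frac16$, together with \eqref{small} and \eqref{cac2}, yields
\begin{equation}\label{fg}
\|W\|_2\le C_0I(\varrho)+C\varsigma,\qquad \|g\|_2+\varrho\|f\|_{3/2}\le C_0\eta I(\varrho)+C\varsigma .
\end{equation}
Here the terms containing $j$ and $F$ contribute $\lesssim\varrho+\ve$.

Let $W_1$ solve the same equation on $\R^2$ with zero initial value, with $f$ and $g$ extended by zero outside $Q_{\varrho/2}$. Then
\[
\|W_1\|_2\le C_0(\|g\|_2+\varrho\|f\|_{3/2}).
\]
For $g$ this follows from Plancherel's theorem. For $f$ it follows from Young's inequality, since the gradient of the heat kernel is locally in $L^{6/5}$ in space-time.

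The function $W-W_1$ is caloric in $Q_{\varrho/2}$. Let $U_1$ be its value at $(t',x)$. For $\vartheta\le1/4$,
\[
|U_1|\le C_0\|W-W_1\|_2,\qquad |W-W_1-U_1|\le C_0\vartheta\|W-W_1\|_2\quad\text{in }Q_{\vartheta\varrho}.
\]
Outside $Z$ we have $u-U-U_1=(W-W_1-U_1)+W_1+g$. On $Z$ we use \eqref{small}. With \eqref{fg} this gives
\[
I(\vartheta\varrho)\le C_0(\vartheta+\vartheta^{-2}\eta)I(\varrho)+C\vartheta^{-2}\varsigma .
\]
Fix $\vartheta=2^{-k}$, and then $\eta$, so that the coefficient of $I(\varrho)$ is at most $1/2$. These are absolute constants.

{\it Step 4. Conclusion.} Iterate $\lfloor m/(2k)\rfloor$ times, starting from $\varrho=r$. We reach a radius $\varrho_*\ge2^{-m/2}r\ge2s$ with $I(\varrho_*)\le C2^{-\kappa_0m}$, where $\kappa_0\in(0,1/20]$ is absolute. By \eqref{cac2},
\[
\fint_{t'-\varrho_*^2/4}^{t'}\|\sqrt\rho\na u\|_{L^2(B_s)}\le C2^{-\kappa_0m}.
\]
The radius $\varrho_*$ does not depend on $t'$. Covering $[t-2\tau,t]$ by such intervals bounds the left-hand side of \eqref{dec} by $C2^{-\kappa_0m}$. If $m=n$, this is at most $Cs^{\kappa_0/10}$. Otherwise, by \eqref{m}, it is at most $Cm^{-8}\le Cb^8n^{-4}\le Cb|\log s|^{-4}$. \hfill$\square$

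\medskip
Where the density is already H\"older continuous, we have a pointwise estimate.

\begin{lemma}\label{schauder}
There are an absolute constant $\eta_1>0$, and $s_0>0$ independent of $\de$, with the following property. Suppose that $s\le s_0$, that $(2\Lambda)^{-1}\le\rho\le2\Lambda$ in $Q_s(t,x)$, and that $s^{3/4}[\ell(t')]_{B_s(x)}\le\eta_1$ for $t-s^2<t'\le t$. Then
\[
\|\na u(t)\|_{L^\infty(B_{s/2}(x))}+s^{3/4}[\na u(t)]_{B_{s/2}(x)}\le C\Big(1+\fint_{Q_s(t,x)}\sqrt\rho|\na u|\Big).
\]
\end{lemma}

{\it Proof.} For a cylinder $Q_r\subset Q_s$, let $\mathcal N(Q_r)$ be the supremum over its time interval of $\|\na u\|_{L^\infty(B_r)}+r^{3/4}[\na u]_{B_r}$. Rescale $Q_r$ to $Q_1$, with $\tilde u=u/r$. At times that were positive, \eqref{ueq} becomes
\[
\tilde u_t-\Delta\tilde u=f:=\big((1+\ve)\na\ell-ru\big)\cdot\na\tilde u-\frac\ga{\ga-1}\na\rho^{\ga-1}.
\]
At times that were negative, the right-hand side $f$ is bounded. By \eqref{mom}, $\|ru\|_{L^8(B_1)}\le Cr^{3/4}$. Let $\phi\in C_c^\infty(B_1)$ equal one on $B_{3/4}$. Then \eqref{prod} gives
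\[
\|\phi f\|_{L^\infty\cC^{-1/4}}\le(C_0\eta_1+Cs^{3/4})\mathcal N(Q_r)+C .
\]
Let $u_1$ solve the heat equation with source $\phi f$ and zero initial value. We bound $u_1$ by \eqref{heat}. The function $\na(\tilde u-u_1)$ is caloric over $B_{3/4}$, so its $C^1$ norm in $Q_{1/2}$ is bounded by its $L^1$ norm. Hence
\begin{equation}\label{Nr}
\mathcal N(Q_{r/2})\le(C_0\eta_1+Cs^{3/4})\mathcal N(Q_r)+C\Big(1+\fint_{Q_r}|\na u|\Big).
\end{equation}

Let $S<\infty$ be the supremum of $(r/s)^4\mathcal N(Q_{r/2}(z))$ over all $Q_r(z)\subset Q_s$. If $z'\in Q_{r/2}(z)$, then $Q_{r/2}(z')\subset Q_s$, so $\mathcal N(Q_{r/4}(z'))\le16(s/r)^4S$. Moreover $\mathcal N(Q_{r/2}(z))\le C_0\sup_{z'}\mathcal N(Q_{r/8}(z'))$. Applying \eqref{Nr} to $Q_{r/4}(z')$, we obtain
\[
S\le(C_0\eta_1+Cs^{3/4})S+C\Big(1+\fint_{Q_s}|\na u|\Big).
\]
For small $\eta_1$ and $s_0$ the first term is absorbed. \hfill$\square$

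\section{A priori estimates along particle paths}

Define the maximal function
\[
\mathcal M(t,x)=1+|u(t,x)|+\sup_{0<\sigma\le1}\fint_{t-\sigma}^t\ \sup_{0<r\le1/2}\Big(\fint_{B_r(x)}\rho|\na u|^2+|\na\sqrt\rho|^2\Big)^{1/2}dt'.
\]
It is continuous for fixed $\de$. By \eqref{bd} and the weak type $(1,1)$ maximal inequality, the inner supremum is bounded in $L^{3/2}((-1,T)\times\T)$. The maximal inequality in time and \eqref{mom} then give
\begin{equation}\label{Mint}
\int_0^T\!\!\int\rho\,\mathcal M^{5/4}\le C .
\end{equation}

Let $X(t)$ solve $\dot X=(u-\ve\na\ell)(t,X)$ for $t>0$, and let $X(t)=X(0)$ for $t<0$. Put $M(t)=\mathcal M(t,X(t))$. We call the path $\Lambda$-good if
\begin{equation}\label{good}
\begin{cases}
|\na\rho_0^\de|\le\Lambda\ \text{ in }B_{1/\Lambda}(X(0)),\qquad \Lambda^{-1}\le\rho(t,X(t))\le\Lambda\ \text{ on }[0,T],\\[2pt]
\displaystyle\int_0^T\big(M^{5/4}+|u(t,X)|^4\big)dt\le\Lambda,\qquad \int_0^T\ve|\na\ell(t,X)|\,dt\le\de .
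\end{cases}
\end{equation}

\begin{proposition}\label{tube}
There are $r_*,\de_*,C_*>0$, depending only on $\Lambda$, $T$, $\ga$ and the data, such that for $\de\le\de_*$, every $\Lambda$-good path and $0\le t\le T$,
\[
(2\Lambda)^{-1}\le\rho\le2\Lambda,\qquad \|\rho(t)\|_{C^{3/4}}+\|u(t)\|_{C^{1,3/4}}\le C_*\qquad\text{in }B_{r_*}(X(t)).
\]
\end{proposition}

The proof uses three parameters, chosen in this order: a large $K\ge2$, a small $R_0$, and a small $\de_*$. The constants $C$ do not depend on them.

\subsection{The shrinking domain}

Let $R(t)=R_0$ for $t\le0$. For $t>0$ let
\begin{equation}\label{R}
\dot R=-K\big(R\lambda M+\ve|\na\ell(t,X)|+\ve\de^{-5/4}\big),\qquad \lambda=\log(1/R).
\end{equation}
As long as $R\ge\de^{1/8}$, \eqref{good} and \eqref{sw} give, for $t'\le t$,
\[
\log\lambda(t)-\log\lambda(t')\le K\Lambda(t-t')^{1/5}+CK\de^{1/8}.
\]
Hence $R\ge R_*$ on $[0,T]$ for some $R_*>0$ independent of $\de\le\de_*$. Moreover,
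\begin{equation}\label{slow}
R(t')^2\le R(t)\qquad\text{if }0\le t-t'\le R_0 .
\end{equation}

For dyadic $s$ put $\tau_s=s^{7/4}$ and
\[
e_s(t,x)=s\fint_{t-s^2}^t\big((\sqrt\rho|\na u|)*\zeta_s\big)(t',x)\,dt'.
\]
Call $s$ active at time $t$ if $\de^{3/2}\le s\le R(t)^{4/\kappa}$. Let $E_s=|\log s|^2e_s$ when $s$ is active and $E_s=0$ otherwise. Define
\begin{equation}\label{Gamma}
\begin{gathered}
G=\sum_sE_s,\qquad \bar G=\sum_s\fint_{t-\tau_s}^tE_s(t')\,dt',\\
\Gamma=\sum_s\int_{t-\tau_s}^t\Big(1-\frac{t-t'}{\tau_s}\Big)E_s(t')\,dt'.
\end{gathered}
\end{equation}
Then $\Gamma\ge0$ and $\pa_t\Gamma=G-\bar G$. Here and below time derivatives are taken from the left.

By \eqref{slow}, only scales $\de^{3/2}\le s\le R(t)^{2/\kappa}\le R(t)^8$ contribute at time $t$. Lemma \ref{cacc} with $U=0$ and \eqref{loc} give $|\na^ie_s|\le Cs^{-i}|\log s|^C$ for $i\le2$. Summing over $s$, we get
\begin{equation}\label{Gb}
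K\Gamma+K|\na\Gamma|\le R^2,\qquad K|\na^2\Gamma|\le\de^{-1}.
\end{equation}

We define the depth $d$ and the domain $D(t)$ by
\[
d(t,x)=R-\big(|x-X|^2+R^2/4\big)^{1/2}-K\Gamma(t,x),\qquad D(t)=\{x\in\R^2:d(t,x)>0\}.
\]
Both are independent of $t$ for $t\le0$. By \eqref{Gb}, $D(t)\subset B_R(X)$ and
\begin{equation}\label{d}
d\le R/2,\quad |\na d|\le2,\quad |\na^2d|\le2\de^{-1},\quad d\ge R/3\ \text{ in }B_{R/4}(X).
\end{equation}
Outside $B_{R/4}(X)$, $d$ increases at rate at least $1/3$ in the direction of $X$. Therefore, if $x\in D(t)$ and $x'$ lies on the segment $[x,X]$,
\begin{equation}\label{cone}
d(t,x')\ge\tfrac15\big(d(t,x)+|x-x'|\big).
\end{equation}
Finally, put
\[
\omega(d)=\lambda|\log d|^{-2},\qquad \Psi=d^{-3/4}\omega(d).
\]
On $(0,R]$ the function $\omega\le1$ is increasing, while $\Psi$ and $\omega(d)/d$ are decreasing functions of $d$. Also $\int_0^R\omega(\sigma)\,d\sigma/\sigma=1$. By \eqref{cone},
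\begin{equation}\label{dini}
\int_{[x,X]}\frac{\omega(d)}d\le5,\qquad x\in D(t).
\end{equation}

We shall propagate the inequality
\begin{equation}\label{H}
|\rho(t,x)-\rho(t,y)|\le\Phi:=\eta_2|x-y|^{3/4}\sqrt{\Psi(t,x)\Psi(t,y)},\qquad x,y\in D(t),
\end{equation}
where $\eta_2>0$ is a small constant depending only on $\Lambda$.

\subsection{Estimates in the shrinking domain}

\begin{lemma}\label{boot}
Suppose that \eqref{H} holds for $t\le t_1$. Then the following statements hold for $t\le t_1$ and $x\in D(t)$.
\begin{enumerate}
\item[(a)] $|\rho(t,x)-\bar\rho|\le C_0\eta_2\le\eta\bar\rho/4$, where $\bar\rho=\rho(t,X(t))$.
\item[(b)] $\bar G(t,x)\le CRM$.
\item[(c)] The hypotheses of Lemma \ref{schauder} hold in $Q_{d/8}(t,x)$, where $d=d(t,x)$.
\item[(d)] If $d\ge\de^{5/4}$ and $V(x)=R\lambda M+G(t,x)$, then at time $t$
\begin{gather}
\|\na u\|_{L^\infty(B_{d/16}(x))}+d^{3/4}[\na u]_{B_{d/16}(x)}\le CV(x)\,\omega(d)/d,\label{grad}\\
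|u(x)-u(X)|\le CV(x).\label{vel}
\end{gather}
\end{enumerate}
\end{lemma}

{\it Proof.} (a) Go from $x=x_0$ to $X$ along the segment in steps of length $d(x_i)/4$; the last step may be shorter. Consecutive depths are comparable. By \eqref{H}, each step changes $\rho$ by at most $C_0\eta_2\omega(d(x_i))$. By \eqref{dini} the sum is at most $C_0\eta_2$. We fix $\eta_2$ so that $C_0\eta_2\le\eta/(4\Lambda)$ and $2\Lambda\eta_2\le\eta_1$.

(b) Let $r\le R^2$. If $|x-X|<r$, then $B_r(x)\subset D(t)$ by \eqref{d}. Otherwise take $x'\in[x,X]$ with $|x-x'|=3r/4$. By \eqref{cone} and \eqref{d}, $B_{r/20}(x')\subset D(t)$. In view of (a), Lemma \ref{decay} applies at $(t,x)$ for every scale $s$ which contributes to $\bar G$. In that lemma
\[
b\le\|\na\sqrt{\rho(t)}\|_{L^2(B_{2R}(X))}\le C_0RM.
\]
Since $s\,(f*\zeta_s)(x)\le C_0\|f\|_{L^2(B_s(x))}$ and $s^2\le\tau_s$, we obtain
\[
\bar G\le C\sum_{s\le R^{2/\kappa}}|\log s|^2\big(s^\kappa+RM|\log s|^{-4}\big)\le CRM .
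\]

(c) We take $R_0$ so small that (b) gives $\bar G\le R\lambda M/4$. At positive times and at points of $D$, \eqref{R} then yields
\[
\pa_td\le\tfrac12\dot R+|\dot X|+K\bar G\le|u(t,X(t))| .
\]
Let $s=d(t,x)/8$. At time $t$ the depth in $B_s(x)$ is at least $6s$. Going backward over a time $s^2$, it decreases by at most $\Lambda^{1/4}s^{3/2}\le2s$, by \eqref{good}. So $d\ge4s$ in $Q_s(t,x)$. By (a) and \eqref{H}, in this cylinder $(2\Lambda)^{-1}\le\rho\le2\Lambda$ and $s^{3/4}[\ell]\le2\Lambda\eta_2\le\eta_1$.

(d) Let $x'\in[x,X]$ and $d'=d(t,x')$. Choose a dyadic $s\in[12d',24d')$. By \eqref{cone}, $\de^{3/2}\le s\le12R$ and $B_{d'/8}(x')\subset B_{s/2}(x)$. By (c) and Lemma \ref{schauder},
\[
\|\na u\|_{L^\infty(B_{d'/16}(x'))}+d'^{3/4}[\na u]_{B_{d'/16}(x')}\le C\,\frac{d'+e_s(t,x)}{d'} .
\]
We claim that $d'+e_s(t,x)\le CV(x)\omega(d')$. For the first term, $d'|\log d'|^2\le R\lambda^2\le\lambda V(x)$. If $s$ is active, then $e_s\le G|\log s|^{-2}\le CV\omega(d')$. If it is not, then $s>R^{4/\kappa}$ and so $\omega(d')\ge c/\lambda$. Since $B_s(x)\subset B_{13R}(X(t))$, in this case $e_s\le CRM\le CV\omega(d')$. This proves the claim.

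Taking $x'=x$ gives \eqref{grad}. Integrating along the segment and using \eqref{dini} gives \eqref{vel}. \hfill$\square$

\subsection{Proof of Proposition \ref{tube}}

Consider the quotient $|\rho(t,x)-\rho(t,y)|/\Phi$, extended by zero when $x=y$ or when one of the points is outside $D(t)$. It is continuous in $(t,x,y)$. At $t=0$ it is less than one for small $R_0$, by \eqref{good} and $\Psi\ge R_0^{-3/4}/\lambda(0)$.

Suppose that it first reaches one at a time $t_1\in(0,T]$. Then there are distinct $x,y\in D(t_1)$ with $\rho(x)-\rho(y)=\Phi$, and Lemma \ref{boot} holds up to $t_1$. Let $d_-\le d_+$ be the depths of these two points.

{\it Step 1. We have $d_-\ge\de^{5/4}$.} By \eqref{sw}, $\eta_2\Psi(d_+)\le3\de^{-3/4}$. For small $\de$ this forces $d_+\ge\de^{9/8}$, which suffices if $d_-\ge d_+/2$. Otherwise $|x-y|\ge d_+/4$, and Lemma \ref{boot}(a) gives
\[
C_0\eta_2\ge\Phi\ge c\,\eta_2(d_+/d_-)^{3/8}|\log d_-|^{-2}.
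\]
Thus $d_-^{-3/8}|\log d_-|^{-2}\le C\de^{-27/64}$. For small $\de$ this implies $d_-\ge\de^{5/4}$.

{\it Step 2. The source terms.} Put $H=V(x)/d(x)+V(y)/d(y)>0$. We claim that
\begin{equation}\label{src}
|u(x)-u(y)|\le CH|x-y|,\qquad |(\rho\div u)(x)-(\rho\div u)(y)|\le CH\Phi .
\end{equation}
Note that $\Phi\ge\eta_2|x-y|^{3/4}\Psi(d_+)$. If $|x-y|<d_+/16$, the claim follows from \eqref{grad} at the deeper point, near which $[\rho]\le Cd_+^{-3/4}$. If $|x-y|\ge d_+/16$, then \eqref{vel} gives $|u(x)-u(y)|\le CHd_+$. In this case \eqref{grad} bounds $|\rho\div u|$ at both points by $CH\omega(d_+)\le CH\Phi$. This proves \eqref{src}.

{\it Step 3. The maximum principle.} Let
\[
\mathcal L=\pa_t+u(x)\cdot\na_x+u(y)\cdot\na_y-\ve\sum_{i=1}^2(\pa_{x_i}+\pa_{y_i})^2 .
\]
The function $\rho(x)-\rho(y)-\Phi$ is nonpositive up to time $t_1$ and vanishes at $(t_1,x,y)$. Hence its image under $\mathcal L$ is nonnegative there. The continuity equation and \eqref{src} give
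\begin{equation}\label{up}
\mathcal L\Phi\le-(\rho\div u)(x)+(\rho\div u)(y)\le CH\Phi .
\end{equation}

On the other hand,
\[
\log\Phi=\log(\eta_2\lambda)+\tfrac34\log|x-y|+\varphi(d(x))+\varphi(d(y)),
\]
where $\varphi(d)=-\frac38\log d-\log|\log d|$. For $d\le R_0$ we have $\frac1{4d}\le-\varphi'\le\frac1{2d}$ and $|\varphi''|\le d^{-2}$. For $z=x,y$, \eqref{Gb} gives
\[
(\pa_t+u\cdot\na)d(z)\le\tfrac12\dot R+|u(z)-\dot X|-KG+K\bar G+R^2|u(z)| .
\]
By \eqref{vel} and $|u(X)|\le M$,
\[
|u(z)-\dot X|+R^2|u(z)|\le CV(z)+\ve|\na\ell(X)|.
\]
Using \eqref{R} and $\bar G\le R\lambda M/4$, we find for large $K$ that
\[
(\pa_t+u\cdot\na)d(z)\le-\frac K8\big(V(z)+\ve\de^{-5/4}\big).
\]
The operator $\pa_{x_i}+\pa_{y_i}$ annihilates $|x-y|$. By \eqref{d} and Step 1, the second-order part of $\mathcal L\Phi/\Phi$ is therefore bounded by $C_0\ve\de^{-5/4}\sum_z1/d(z)$. Since $\dot\lambda\ge0$, \eqref{src} yields
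\[
\frac{\mathcal L\Phi}\Phi\ge\Big(\frac K{32}-C\Big)\Big(H+\ve\de^{-5/4}\sum_{z=x,y}\frac1{d(z)}\Big).
\]
For $K$ large in terms of $C$, this contradicts \eqref{up}. Hence \eqref{H} holds on $[0,T]$.

Finally, let $r_*=R_*/4$. In $B_{r_*}(X(t))$ we have $d\ge R_*/3$. The bounds on $\rho$ follow from \eqref{H} and Lemma \ref{boot}(a). The bounds on $\na u$ follow from Lemma \ref{boot}(c), Lemma \ref{schauder} and \eqref{bd}. Together with \eqref{mom}, they also bound $u$. \hfill$\square$

\section{Proof of Theorem \ref{main}}

\subsection{Compactness results}

\begin{lemma}\label{comp}
Along a sequence $\de\to0$, for all $T>0$ and $p<\infty$,
\[
\rho^\de\to\rho\ \text{ in }C([0,T];L^p),\qquad \sqrt{\rho^\de}u^\de\to\sqrt\rho u\ \text{ in }L^p((0,T)\times\T),
\]
and $u^\de\to u$ a.e. in $\{\rho>0\}$. The limit is a global weak solution satisfying Theorem \ref{main}(iv).
\end{lemma}

{\it Proof.} We argue as in \cite{MV,LX}. By Lemma \ref{apriori}, $\rho^\de$ is bounded in $L^\infty W^{1,3/2}$ and $\rho^\de_t$ in $L^\infty W^{-1,3/2}$. Likewise $\rho^\de u^\de$ is bounded in $L^2W^{1,3/2}$ and its time derivative in $L^2W^{-1,3/2}$. The Aubin--Lions lemma, \eqref{mom} and a diagonal argument give the convergence of $\rho^\de$, and the a.e. convergence of $\rho^\de u^\de$. This defines $u$ on $\{\rho>0\}$; we put $u=0$ elsewhere.

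The functions $\sqrt{\rho^\de}u^\de$ are bounded in every $L^p$ and converge a.e. on $\{\rho>0\}$. Moreover,
\[
\iint_{\{\rho=0\}}\rho^\de|u^\de|^2\le C\Big(\iint_{\{\rho=0\}}\rho^\de\Big)^{1/2}\to0 .
\]
This gives the second convergence. In addition, $\na\sqrt{\rho^\de}$ converges weakly in $L^2$, while $\ve\na\rho^\de$ and $\ve\na\rho^\de\otimes u^\de$ tend to zero in $L^1$. We may therefore pass to the limit in the conservative form of \eqref{app}.

Finally, a weak limit $\mathbb A$ of $\sqrt{\rho^\de}\na u^\de$ satisfies $\sqrt\rho\,\mathbb A=\na(\rho u)-2\na\sqrt\rho\otimes\sqrt\rho u$. Hence $\mathbb A=\sqrt\rho\na u$ in $\cR$, and (iv) follows from \eqref{en}. \hfill$\square$

\begin{lemma}\label{ae}
Let $T>0$. For a.e. $a\in O$ there are a path $X$ with $X(0)=a$ and $\dot X=u(t,X)$ on $[0,T]$, and a radius $r>0$, with the following property. In the tube $\{|x-X(t)|<r\}$ the density is bounded below by a positive constant, $\rho\in L^\infty_tC^{3/4}_x$, and $u\in L^\infty_tC^{1,3/4}_x$.
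\end{lemma}

{\it Proof.} The flow $X^\de$ of $j^\de/\rho^\de$ transports $\rho_0^\de dx$ to $\rho^\de(t)dx$. Along it, $\frac d{dt}\ell^\de=-\div u^\de+\ve\Delta\ell^\de$. By \eqref{bd}, \eqref{mom}, \eqref{sw} and \eqref{Mint},
\[
\int\rho_0^\de(a)\int_0^T\Big(\Big|\frac{d\ell^\de}{dt}\Big|+\mathcal M^{5/4}+|u^\de|^4+\de^{-3/2}\ve|\na\ell^\de|\Big)(t,X^\de(t,a))\,dt\,da\le C,
\]
with $C$ independent of $\Lambda$.

Fix a compact set $O'\subset O$. For large $\Lambda$ and small $\de$, the first condition in \eqref{good} holds for all $a\in O'$, and $|\log\rho_0^\de|\le\frac12\log\Lambda$ on $O'$. By Chebyshev's inequality, the set of $a\in O'$ whose path is not $\Lambda$-good has measure at most $C(O')(1/\log\Lambda+\de^{1/2})$. We apply Fatou's lemma and let $\Lambda\to\infty$. It follows that for a.e. $a\in O$ there is $\Lambda$ such that $X^\de(\cdot,a)$ is $\Lambda$-good for infinitely many $\de$ in the sequence of Lemma \ref{comp}.

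By \eqref{good}, these paths satisfy $|X^\de(t)-X^\de(t')|\le\Lambda^{1/4}|t-t'|^{3/4}+\de$. A subsequence thus converges uniformly to a path $X$. The bounds of Proposition \ref{tube} pass to the limit in the tube of radius $r_*/2$ around $X$. In this tube $u^\de\to u$ in $L^1_tL^\infty_x$, by the a.e. convergence and the uniform $C^1_x$ bound. Hence $\dot X=u(t,X)$. \hfill$\square$

\subsection{Higher order estimates}

\begin{lemma}\label{smooth}
For a path as in Lemma \ref{ae}, $(t,X(t))\in\cR$ for $0\le t<T$.
\end{lemma}

{\it Proof.} The velocity is Lipschitz in $x$ in the tube. Its flow $X(t,\cdot)$ is therefore defined on a disc $B\subset O$ around $a$ and stays in the tube. It consists of $C^{1,3/4}$ diffeomorphisms. Put $v=u(t,X)$ and
\[
\mathsf F=\na X=\mathbb I+\int_0^t\na v\,dt',\qquad J=\det\mathsf F,\qquad \mathsf A=\mathsf F^{-1}(\mathsf F^{-1})^{\rm tr}.
\]
Changing variables in the weak formulation gives $\rho(t,X)J=\rho_0$ and
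\[
\rho_0\pa_tv_i=\div\big(\rho_0\mathsf A\na v_i-\rho_0^\ga J^{1-\ga}\mathsf F^{-1}e_i\big),\qquad v(0)=u_0,
\]
where $e_1,e_2$ is the standard basis. After division by $\rho_0$ this takes the form
\[
v_t-\div(\mathsf A\na v)=\div\mathsf B_1(a,\mathsf F)+\mathsf B_2(a,\mathsf F,\na v),
\]
with smooth $\mathsf B_1,\mathsf B_2$. The matrix $\mathsf A$ is uniformly elliptic and is Lipschitz in $t$ with values in $C^{3/4}$. By freezing the coefficients, \eqref{heat} with $\sigma=-1/4$ holds for $\pa_t-\div(\mathsf A\na)$ and compactly supported functions.

Suppose that $v\in L^\infty(0,T;C^{n,3/4}_{\rm loc}(B))$ for some $n\ge1$; this is known for $n=1$. Let $z$ be a spatial difference quotient of a derivative of $v$ of order $n-1$. Then
\[
z_t-\div(\mathsf A\na z)=\div\Big(\mathsf E\int_0^t\na z\,dt'\Big)+f .
\]
Locally in $B$ and uniformly in the increment, $z$ and $\mathsf E$ are bounded in $L^\infty\cC^{3/4}$, and $f$ is bounded in $L^\infty\cC^{-1/4}$.

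Multiply the equation by $\phi\in C_c^\infty(B)$. The terms containing $\na\phi$ are bounded in $L^\infty\cC^{-1/4}$ by \eqref{prod}. Hence
\[
\|\phi z(t)\|_{\cC^{7/4}}\le C+C\int_0^t\|\phi z\|_{\cC^{7/4}}dt'.
\]
Gronwall's inequality gives $v\in L^\infty(0,T;C^{n+1,3/4}_{\rm loc}(B))$. By induction $v$ is smooth in space, and by the equation it is smooth in time. Thus $X$ is smooth, and so is $(\rho,u)$ on the image of $[0,T)\times B$. \hfill$\square$

\subsection{Proof of Theorem \ref{main}}

Take the solution of Lemma \ref{comp}, for which (iv) is already proved. Let $O_T$ be the set of $a\in O$ such that the integral curve of $u$ starting at $(0,a)$ exists in $\cR$ on $[0,T]$. Since $u$ is smooth in the open set $\cR$, the set $O_T$ is open. The flow is smooth on $[0,T]\times O_T$, it is injective at each time, and it satisfies $\rho(t,X)\det\na_aX=\rho_0$.

Lemmas \ref{ae} and \ref{smooth}, applied with $T+1$, show that $|O\setminus O_T|=0$. Therefore, for every $t\le T$,
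\[
\int_{\cR_t}\rho(t)\,dx\ge\int_{X(t,O_T)}\rho(t)\,dx=\int_{O_T}\rho_0\,dx=\int_{\T}\rho(t)\,dx .
\]
This proves (i) and (ii).

It remains to prove (iii). By \eqref{bd} and \eqref{tru}, $\rho$ is bounded in $L^2$ uniformly in time. Its mass is constant, so $\int\rho^{\ga/2}\ge c>0$ for all $t$. By (i), $\rho^{\ga/2}$ vanishes a.e. on $\Sigma_t=\T\setminus\cR_t$. If $|\Sigma_t|>0$, \eqref{tru} gives
\[
c\,|\Sigma_t|^{1/q}\le C_0\sqrt q\,\|\na\rho^{\ga/2}(t)\|_{L^2}.
\]
With $q=2\log(e/|\Sigma_t|)$ we obtain $1/\log(e/|\Sigma_t|)\le C\|\na\rho^{\ga/2}(t)\|_{L^2}^2$. The right-hand side is integrable on $(0,\infty)$ by \eqref{bd}. This completes the proof of Theorem \ref{main}. \hfill$\square$

\end{document}
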